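\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.5in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FG}{\mathrm{FG}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cart}{Cart}

\title{A Chromatic Splitting in Heights Congruent to $n$ Modulo $n^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, at every prime, the $K(n)$-local sphere is a summand of
$L_{K(n)}L_{K(h)}\Ss$ whenever $h\geq n$ and $h\equiv n \pmod{n^2}$. This is the
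$K(n)$-local part of the weak chromatic splitting conjecture at these heights.
It follows that an element of the stable stems which is detected at one
chromatic height is detected at infinitely many. For instance, the hidden
$2$-extension in the $54$-stem is visible at every height congruent to $2$
modulo $4$.
\end{abstract}
\maketitle

Beyond the range of stem-by-stem calculations such as \cite{IWX} and \cite{Bur},
our main source of explicit information about the stable homotopy groups of
spheres is the sequence of $K(n)$-local spheres $L_{K(n)}\Ss$. A basic problem is
to understand how the different heights are related. Hopkins' chromatic
splitting conjecture \cite{Hov} proposes that each height remembers the lower
ones. Its weak form asks for a retraction of
$L_{h-1}\Ss_p\to L_{h-1}L_{K(h)}\Ss$, and hence for a retraction of
\begin{equation}\label{eq:unit}
  L_{K(n)}\Ss\longrightarrow L_{K(n)}L_{K(h)}\Ss
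\end{equation}
for every $n<h$.

For $h=2$ this retraction is obtained from detailed calculations in the
$K(2)$-local sphere \cite{SY,GHM,BGH}, and the rational part of the conjecture
is known at all heights \cite{BSSW}. On the other hand, \eqref{eq:unit} does not
always split; we recall an example with $(n,h)=(p-1,p)$ at the end of the paper.
One is therefore led to ask which higher heights remember a given height $n$.
To our knowledge, no pair $2\leq n<h$ was previously known for which
\eqref{eq:unit} splits at all primes. We give an arithmetic progression of such
$h$ for every $n$.

\begin{thm}\label{thm}
Let $p$ be any prime and let $1\leq n\leq h$ with $h\equiv n\pmod{n^2}$. There
is a map of spectra $r\colon L_{K(h)}\Ss\to L_{K(n)}\Ss$ with $r(1)=1$.
Equivalently, the map \eqref{eq:unit} admits a retraction.
\end{thm}

\begin{cor}\label{cor}
Let $n$ and $h$ be as in Theorem~\ref{thm}.
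\begin{enumerate}
\item A map of finite spectra which is nonzero $K(n)$-locally is nonzero
$K(h)$-locally.
\item If $\alpha\in\pi_*\Ss$ is nonzero in $\pi_*L_{K(n)}\Ss$, then there is a
generalized Moore spectrum $Z$ of type $h$, with bottom cell $\iota$ and
$v_h$-self map $v$, such that $v^k\iota\alpha\neq0$ for all $k\geq 0$.
\end{enumerate}
\end{cor}

For example, at $p=2$ Burklund \cite{Bur} shows that $\kappa\bar\kappa^2=2x$ for
some $x\in\pi_{54}\Ss$. The class $\kappa\bar\kappa^2$ is nonzero in
$L_{K(2)}\mathrm{tmf}$ (see \cite{BR}). So $x$ has order at least $4$ in
$\pi_{54}L_{K(h)}\Ss$ for $h=2,6,10,\dots$.

The proof of Theorem~\ref{thm} involves no calculation of homotopy groups. We
write down a curve in the height $h$ Lubin--Tate space which is fixed pointwise
by a copy of the height $n$ Morava stabilizer group, and whose generic point has
height $n$. The map $r$ is obtained by restricting to this point. To carry out
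the restriction on spectra we use a variant of the splitting algebra of
Stapleton \cite{Sta}, which extends that of Hopkins, Kuhn and Ravenel
\cite{HKR}. Comparing heights through a degenerating formal group goes back to
Torii \cite{Tor}, and we recall the idea of passing to perfections from work of
Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou on adjacent heights. The
new ingredient is the fixed curve.

Let $\FG$ be the category of pairs $(B,\Gamma)$ consisting of a commutative ring
and a one-dimensional formal group over it. A morphism
$(B,\Gamma)\to(B',\Gamma')$ is a ring map together with an isomorphism
$\Gamma_{B'}\cong\Gamma'$. For an even periodic $\E_\infty$-ring $A$ we write
$\Gamma_A$ for its formal group, and also for base changes of it, and we write
$I_t=(p,v_1,\dots,v_{t-1})\subset\pi_0A$. We rely on the following facts about
Lubin--Tate theories.

\begin{itemize}
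\item To a perfect $\F_p$-algebra $P$ and a formal group $\Gamma$ of height
exactly $t$ over $P$ there is functorially associated a $K(t)$-local even
periodic $\E_\infty$-ring $E(P,\Gamma)$. The sequence $p,v_1,\dots,v_{t-1}$ is
regular on its homotopy, reduction modulo $I_t$ recovers $(P,\Gamma)$, and
\[
  \Map_{\E_\infty}(E(P,\Gamma),A)\simeq
  \Hom_{\FG}\big((P,\Gamma),(\pi_0A/I_t,\Gamma_A)\big)
\]
for every $K(t)$-local even periodic $\E_\infty$-ring $A$
\cite[Theorem 5.0.2 and \S5.4]{Lur}. In particular, if $p,v_1,\dots,v_{t-1}$ is
regular on $\pi_0A$ and $\pi_0A/I_t$ is perfect, then there is a natural
equivalence
\begin{equation}\label{eq:recognition}
  E(\pi_0A/I_t,\Gamma_A)\simeq A .
\end{equation}
Indeed, both sides are $K(t)$-local and the canonical map is an equivalence
modulo $I_t$.

\item If $k$ is a finite field, then
$\pi_0E(k,\Gamma)\cong W(k)[[u_1,\dots,u_{t-1}]]$ carries the universal
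deformation of $\Gamma$ \cite{LT}. That is, if $R$ is a complete Noetherian
local ring, then local morphisms from this pair to $(R,G)$ correspond bijectively
to morphisms of special fibers. For a profinite set $X$ we have
$\pi_*E(C(X,k),\Gamma)\cong C(X,\pi_*E(k,\Gamma))$, where $C(X,-)$ denotes
continuous functions.

\item Let $q=p^n$ and let $\Gamma_n$ be the Honda formal group of height $n$ over
$\F_q$. Its endomorphism ring, over $\F_q$ or any extension field, is
\[
  \cO=W(\F_q)\langle S\rangle/(S^n=p,\ Sw=w^\sigma S),
\]
the maximal order in a central division algebra of dimension $n^2$ over
$\mathbb{Q}_p$. Put $U=\cO^\times$. By Devinatz and Hopkins \cite{DH} (see also
\cite[\S1]{BG}),
\begin{equation}\label{eq:DH}
  \Tot E(C(U^\bullet,\F_q),\Gamma_n)\simeq L_{K(n)}\Ss_{W(\F_q)},
\end{equation}
where $\Ss_{W(-)}$ denotes the spherical Witt vectors \cite[Example 5.2.7]{Lur}.
\end{itemize}

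In \eqref{eq:DH} and below we use the following notation. A continuous action of
$U$ on a pair $(B,\Gamma)$, with $B$ a topological ring, gives a cosimplicial
object $(C(U^\bullet,B),\Gamma)$ of $\FG$ by the usual formulas for group
cochains. Theorem~\ref{thm} is trivial for $h=n$, so from now on we assume
$h>n$. We write
\[
  d=h-n,\qquad h=mn,\qquad\text{so that } m>1 \text{ and } m\equiv1\pmod n .
\]
Finally, $R=\F_q[[u]]$ and $K$ is the completion of an algebraic closure of
$\F_q((u))$, with its valuation topology.

We begin with the curve.

\begin{lem}\label{lem:curve}
There is a formal group $G$ over $R$ with a ring map $\cO\to\End_R(G)$ such that
\begin{enumerate}
\item the special fiber $\bar G$ has height $h$,
\item the formal group $G_K$ has height $n$, and $\cO\to\End_K(G_K)$ is an
isomorphism,
\item in any coordinate, each coefficient of the power series by which $g\in U$
acts is a locally constant function of $g$.
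\end{enumerate}
\end{lem}

\begin{proof}
We use Cartier theory \cite[Chapter IV]{Zin}. The $p$-typical Cartier ring
$\Cart(R)$ contains $W(R)$ and elements $F$ and $V$, with $FV=VF=p$ and
$wV=Vw^\sigma$ for $w\in W(R)$. For any $\theta=\sum_{i\geq0}V^iw_i$ with
$w_i\in W(R)$, the left module
\[
  M=\Cart(R)/\Cart(R)(F-\theta)
\]
is the Cartier module of a one-dimensional formal group over $R$
\cite[Theorem 4.39]{Zin}. In particular $V$ is injective on $M$. The
construction commutes with base change. Over a perfect field, if $V\theta$ has
leading term $V^tw$ with $w$ a unit, then $pM=V^tM$ and the formal group has
height $t$.

Set
\[
  \Pi=V[u]+V^m .
\]
Moving all scalars to the right, we can write $\Pi^n=V\theta$ with $\theta$ as
above. Let $G$ be the resulting formal group and let $e\in M$ be the generator.
Modulo $u$ we have $\Pi^n=V^h$, which proves (1). Since $m>1$, the leading term
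of $\Pi^n$ is $V^n[u^{1+p+\dots+p^{n-1}}]$, so $G_K$ has height $n$.

Because $m\equiv1\pmod n$, the automorphisms $\sigma^m$ and $\sigma$ of
$W(\F_q)$ agree. Hence
\[
  w\,\Pi=\Pi\,w^\sigma\qquad\text{for } w\in W(\F_q).
\]
It follows that $p-\Pi^n=V(F-\theta)$ commutes with every element $x$ of the
subring generated by $W(\F_q)$ and $\Pi$. Thus
$V(F-\theta)xe=xV(F-\theta)e=0$, and so $(F-\theta)xe=0$. Therefore $e\mapsto xe$
defines an endomorphism of $M$. This assignment reverses products and sends
$p-\Pi^n$ to zero, so it defines a ring map $\cO\to\End_R(G)$ under which $S$
acts by $e\mapsto\Pi e$.

As $K$ is algebraically closed, $G_K\cong(\Gamma_n)_K$ and
$\End_K(G_K)\cong\cO$. A $\Z_p$-algebra endomorphism of $\cO$ is an isomorphism:
after inverting $p$ it is an injective endomorphism of a finite-dimensional
division algebra, and the maximal order is unique. This proves (2). If
$g\equiv g'\pmod{p^j}$, then $g-g'$ is a multiple of $[p^j]$. As $R$ has
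characteristic $p$, the two power series then agree below degree $p^j$. This
proves (3).
\end{proof}

Next we pass from height $h$ to height $n$. Let $\mathcal{C}$ be the full
subcategory of $\E_\infty$-rings on the objects $E(C(X,\F_q),\bar G)$, where $X$
is a profinite set. For $A\in\mathcal{C}$ put
\[
  \bar A=(\pi_0A/I_n)[v_n^{-1}]\cong C(X,\F_q)[[u_n,\dots,u_{h-1}]][u_n^{-1}],
\]
and let $\bar A_\perf=\bigcup_j\bar A^{1/p^j}$. The scheme $\Spec\bar A$ is the
locus where $\Gamma_A$ has height exactly $n$, so $A\mapsto(\bar A_\perf,\Gamma_A)$
is a functor $\mathcal{C}\to\FG$.

\begin{lem}\label{lem:perf}
There is a map of $\E_\infty$-rings $A\to E(\bar A_\perf,\Gamma_A)$, natural in
$A\in\mathcal{C}$.
\end{lem}

\begin{proof}
Let $H$ be the $p$-divisible group over $\pi_0A$ with
$H[p^j]=\Spec\pi_0A^{B\Z/p^j}$. A coordinate $z$ on $\Gamma_A$ embeds each
$H[p^j]$ in the affine line. Let $\Lambda_j=(\Z/p^j)^d$, with character group
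$\Lambda_j^*$. The ring $\pi_0A^{B\Lambda_j}$ is finite free over $\pi_0A$ and
classifies homomorphisms $\phi\colon\Lambda_j^*\to H[p^j]$ \cite[\S5]{HKR}.
Define
\begin{gather*}
  B_j=L_{K(n)}\Big(A^{B\Lambda_j}\big[z(\phi(\chi))^{-1}:
  0\neq\chi\in\Lambda_j^*\big]\Big),\\
  A_j=B_j^{h\Aut(\Lambda_j)},\qquad
  A_\infty=L_{K(n)}\operatorname*{colim}_jA_j ,
\end{gather*}
where the colimit is formed using the reductions $\Lambda_{j+1}\to\Lambda_j$. A
change of coordinate multiplies $z(\phi(\chi))$ by a unit. So all of these are
$\E_\infty$-$A$-algebras which depend functorially on $A$. By
\eqref{eq:recognition} it suffices to show that $A_\infty$ is even periodic, that
$p,\dots,v_{n-1}$ is regular on $\pi_0A_\infty$, and that the quotient is the
$\bar A$-algebra $\bar A_\perf$.

Recall that if $p,\dots,v_{n-1}$ is regular on the homotopy of an even periodic
ring, then $K(n)$-localization has the effect of inverting $v_n$ and completing
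at $I_n$ on homotopy groups (see \cite[Proposition 7.10]{HS}). This applies to
the ring inside the parentheses, which is flat over $A$. Put
$\bar B_j=\pi_0B_j/I_n$.

\begin{itemize}
\item Over $\bar A$ the connected part of $H$ has constant height $n$. So there
is an exact sequence of finite flat group schemes
\[
  0\to H^0[p^j]\to H[p^j]\to H^{\mathrm{et}}[p^j]\to0
\]
with $H^0[p^j]$ infinitesimal of order $p^{jn}$ and $H^{\mathrm{et}}[p^j]$
\'etale locally isomorphic to $(\Z/p^j)^d$ \cite[Chapter II, \S4]{Mes}. The
subgroup $H^0[p^j]$ is the kernel of the $jn$-fold Frobenius, so $z^{p^{jn}}$ is
a function on $H^{\mathrm{et}}[p^j]$.

\item Let $T_j$ be the $\bar A$-algebra which classifies splittings of this
sequence. \'Etale locally a splitting is a lift of a basis. So $T_j$ is finite
locally free of rank $p^{jnd}$, and the $p^{jn}$-th power of each of its elements
lies in $\bar A$. The elements $z(\phi(\chi))$ with $\chi\neq0$ are all units
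exactly when $\phi$ is injective on geometric fibers, that is, when $\phi$
induces an isomorphism $\Lambda_j^*\cong H^{\mathrm{et}}[p^j]$. Hence
$\Spec\bar B_j\to\Spec T_j$ is an $\Aut(\Lambda_j)$-torsor.

\item Suppose that $X$ is a point. We claim that $\bar B_j$ is a normal domain.
Let $f(z)$ be the Weierstrass polynomial of $[p](z)$. Let $D_j$ be the
$\pi_0A$-algebra which classifies homomorphisms $\psi\colon(\Z/p^j)^h\to H[p^j]$
with $f(z)=\prod_{pa=0}(z-z(\psi(a)))$. By Drinfeld \cite[Proposition 4.3]{Dri},
$D_j$ is a regular local ring, and the coordinates $x_1,\dots,x_h$ of the images
of the basis vectors are a regular system of parameters. The regular local ring
$D_j/(x_1,\dots,x_n)$ classifies homomorphisms $\phi\colon\Lambda_j^*\to H[p^j]$
such that
\begin{equation}\label{eq:level}
  f(z)=\prod_{p\chi=0}\big(z-z(\phi(\chi))\big)^{p^n}.
\end{equation}
Equation \eqref{eq:level} forces $I_n=0$, and it shows that $v_n$ is invertible
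exactly where $\phi$ is injective on geometric fibers. Conversely,
\eqref{eq:level} holds over $\bar B_j$. There $f(z)=f_1(z^{p^n})$ with $f_1$ monic
of degree $p^d$, and the elements $z(\phi(\chi))^{p^n}$ with $p\chi=0$ are $p^d$
roots of $f_1$ whose differences are units. Thus
$\bar B_j\cong(D_j/(x_1,\dots,x_n))[v_n^{-1}]$, which proves the claim.

\item Still assuming that $X$ is a point, it follows that
$T_j=\bar B_j^{\Aut(\Lambda_j)}$ is a normal domain. By the second item it is
contained in $\bar A^{1/p^{jn}}$. The latter ring is free of rank $p^{jnd}$ over
$\bar A$, on monomials in roots of the $d$ variables $u_n,\dots,u_{h-1}$. So the
two rings have the same fraction field, and normality gives
\[
  T_j=\bar A^{1/p^{jn}}.
\]
The same formula holds for general $X$ by base change: since $C(X,\F_q)$ is
perfect, $\bar A^{1/p^{jn}}$ is free over $\bar A$ on the same monomials.

\item For $0\leq i\leq n$ the module $\pi_*B_j/I_i$ is complete for the
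$I_n$-adic filtration, and the layers of this filtration are equivariant
$\bar B_j$-modules. By Galois descent the layers have no higher
$\Aut(\Lambda_j)$-cohomology, and so neither does $\pi_*B_j/I_i$. It follows that
$\pi_*A_j=(\pi_*B_j)^{\Aut(\Lambda_j)}$, and that $p,\dots,v_{n-1}$ is regular on
$\pi_0A_j$ with quotient $T_j$.
\end{itemize}

Passing to the colimit and completing, we find that $A_\infty$ is even periodic
and that $p,\dots,v_{n-1}$ is regular on $\pi_0A_\infty$ with quotient
$\bigcup_j\bar A^{1/p^{jn}}=\bar A_\perf$.
\end{proof}

The last lemma removes the large coefficient field. In it $U$ acts on
$(K,\Gamma_n)$ through automorphisms of $\Gamma_n$, and trivially on $K$. The
rings $C(U^k,K)$ are perfect, because Frobenius is a homeomorphism of $K$.

\begin{lem}\label{lem:retract}
The unit $L_{K(n)}\Ss\to\Tot E(C(U^\bullet,K),\Gamma_n)$ admits a retraction.
\end{lem}

\begin{proof}
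Let $K^\delta$ be $K$ with the discrete topology. We first show that
\begin{equation}\label{eq:discrete}
  E(C(U^\bullet,K^\delta),\Gamma_n)\longrightarrow E(C(U^\bullet,K),\Gamma_n)
\end{equation}
is an equivalence on totalizations. By the Bousfield--Kan spectral sequence it is
enough to show that applying $\pi_t$ gives a quasi-isomorphism for each $t$. Both
sides are $I_n$-adically complete, so we may check this on the layers of the
$I_n$-adic filtration. There the map is the inclusion of continuous cochain
complexes
\[
  C(U^\bullet,K^\delta\otimes_{\F_q}N)\longrightarrow C(U^\bullet,K\otimes_{\F_q}N),
\]
where the finite $U$-module $N$ is a layer of $\pi_tE(\F_q,\Gamma_n)$.

Both $K^\delta$ and $K$ are complete linearly topologized $\F_q$-vector spaces. So
these complexes are obtained by taking continuous $\F_q[[U]]$-linear maps out of
the completed bar resolution of $\F_q$. The ring $\F_q[[U]]$ is Noetherian, since
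$U$ is a compact $p$-adic analytic group \cite{Laz}. Hence the bar resolution is
continuously chain homotopy equivalent to a resolution $P_\bullet$ by finitely
generated free modules. Using $P_\bullet$, both complexes become
$K\otimes_{\F_q}\Hom_{\F_q[[U]]}(P_\bullet,N)$ and the map becomes the identity.
This proves the claim about \eqref{eq:discrete}.

Now $C(U^\bullet,K^\delta)=C(U^\bullet,\F_q)\otimes_{\F_q}K$, so
\eqref{eq:recognition} gives a cosimplicial equivalence
\[
  E(C(U^\bullet,K^\delta),\Gamma_n)\simeq
  L_{K(n)}\Big(E(C(U^\bullet,\F_q),\Gamma_n)\otimes_{\Ss_{W(\F_q)}}\Ss_{W(K)}\Big).
\]
Lifting an $\F_q$-basis of $K$ which contains $1$ exhibits $\Ss_{W(K)}$ as the
$p$-completion of a free $\Ss_{W(\F_q)}$-module. Projection onto the basis
element $1$ therefore gives a unital cosimplicial map to
$E(C(U^\bullet,\F_q),\Gamma_n)$. By \eqref{eq:DH} its totalization is a unital
map to $L_{K(n)}\Ss_{W(\F_q)}$. Finally, an $\F_p$-basis of $\F_q$ containing $1$
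gives a unital map $\Ss_{W(\F_q)}\to\Ss_p$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $G$ be as in Lemma~\ref{lem:curve}. The action of $U$ on $\bar G$ defines a
cosimplicial object
\[
  A^\bullet=E(C(U^\bullet,\F_q),\bar G)
\]
of $\mathcal{C}$, with $\pi_0A^\bullet=C(U^\bullet,\pi_0A^0)$.

\begin{itemize}
\item As $G$ is a deformation of $\bar G$, it is classified by a local morphism
$\rho\colon(\pi_0A^0,\Gamma_{A^0})\to(R,G)$ in $\FG$.

\item The group $U$ acts on the source of $\rho$ by functoriality. It acts on the
target through automorphisms of $G$, fixing $R$. For $g\in U$ the morphisms
$\rho g$ and $g\rho$ agree on special fibers, so they are equal. Thus $\rho$ is
equivariant.

\item Composing functions with $\rho$ and with the inclusion $R\subset K$ gives a
map
\[
  (\pi_0A^\bullet,\Gamma_{A^\bullet})\longrightarrow(C(U^\bullet,K),G_K)
\]
in $\FG$. It is cosimplicial, because this can be checked at each point of $U^k$,
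where it follows from the previous item.

\item Since $G_K$ has height exactly $n$, this map kills $I_n$ and inverts $v_n$.
Its target is perfect, so it extends uniquely to a cosimplicial map out of
$(\bar A^\bullet_\perf,\Gamma_{A^\bullet})$.

\item By Lemma~\ref{lem:curve}(2), an isomorphism $G_K\cong(\Gamma_n)_K$ carries
the action of $U$ on $G_K$ to the standard one, up to a continuous automorphism
of $U$. So $(C(U^\bullet,K),G_K)$ is isomorphic to the cosimplicial object in
Lemma~\ref{lem:retract}.
\end{itemize}

The ring $\Tot A^\bullet$ is $K(h)$-local, so it receives a unit map from
$L_{K(h)}\Ss$. We define $r$ to be the composite
\begin{multline*}
  L_{K(h)}\Ss\longrightarrow\Tot A^\bullet
  \longrightarrow\Tot E(\bar A^\bullet_\perf,\Gamma_{A^\bullet})\\
  \longrightarrow\Tot E(C(U^\bullet,K),G_K)\longrightarrow L_{K(n)}\Ss ,
\end{multline*}
in which the second map comes from Lemma~\ref{lem:perf} and the last from
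Lemma~\ref{lem:retract}. Each map preserves the unit, so $r(1)=1$. Hence
$L_{K(n)}r$ is a retraction of \eqref{eq:unit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For a finite spectrum $Y$, the map $Y\to L_{K(n)}Y$ factors as
\[
  Y\longrightarrow Y\otimes L_{K(h)}\Ss\xrightarrow{\ 1\otimes r\ }Y\otimes L_{K(n)}\Ss .
\]
This proves (1). For (2), write $L_{K(h)}\Ss=\lim_iL_{K(h)}Z_i$ for a tower of
generalized Moore spectra $Z_i$ of type $h$. The homotopy groups of each
$L_{K(h)}Z_i$ are finite \cite[\S\S7--8]{HS}, so there is no $\lim^1$ term. By
(1), the class $\iota\alpha$ is then nonzero in $\pi_*L_{K(h)}Z_i$ for some $i$.
A $v_h$-self map of $Z_i$ is a $K(h)$-equivalence, so none of its powers kills
$\iota\alpha$.
\end{proof}

Let us close with the limits of the argument. The congruence is exactly the
condition under which a fixed curve exists. If all of $\Aut(G_K)$ is defined over
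$R$, then so is $\cO$, which is spanned by its units. It then acts on the Tate
module of the \'etale part of the generic fiber of $G[p^\infty]$, and so $n^2$
divides the rank $h-n$ of this module.

Some condition on $h$ is also needed in the theorem itself. For $p\geq5$ the class
$\beta_1^{(p-1)^2}$ is nonzero $K(p-1)$-locally, by the Hopkins--Miller
calculation recorded in \cite{Nav}. It vanishes $K(p)$-locally, because its
Adams--Novikov filtration is at least $2(p-1)^2$, which exceeds the cohomological
dimension $p^2$ of the height $p$ stabilizer group. We claim no credit for this
example, which we recall from work announced by OpenAI in 2026.

We do not know whether \eqref{eq:unit} splits for all sufficiently large $h$. We
also do not prove that the retractions for different $n$ are compatible, so
Theorem~\ref{thm} does not split $L_n\Ss_p$ off $L_nL_{K(h)}\Ss$. In particular we
leave open whether every nonzero element of $\pi_*\Ss_{(p)}$ is detected at some
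height.

\end{document}
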